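\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\p}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lb}[2]{[{#1}\,{}_\lambda\,{#2}]}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
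\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cur}{\mathsf j}

\title[Heterotic vertex algebras]{Heterotic vertex algebras and the quantum Hull--Strominger system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a sheaf of vertex algebras with the field content of the heterotic sigma model. Its anomaly is the Green--Schwarz anomaly, computed with the Chern connection. Our main theorem states that its supercurrents satisfy the $N=2$ superconformal relations if and only if the metrics solve the Hull--Strominger system with one explicit correction term. The statement is exact in $\alpha'$ and needs no instanton condition on the tangent bundle. BRST reduction yields the $(0,2)$ elliptic genus. We solve the corrected system on non-K\"ahler torus fibrations over $K3$ surfaces, adjoin the winding sectors, and obtain $(0,2)$ mirror pairs of threefolds with different fundamental groups.
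\end{abstract}

\maketitle

\section{Introduction}

A supersymmetric compactification of the heterotic string has two descriptions. On the target, it is a complex manifold with a solution of the Hull--Strominger system \cite{Hull,Str}, whose metric is usually not K\"ahler. On the worldsheet, it is a conformal field theory with $(0,2)$ supersymmetry, that is, with an $N=2$ superconformal algebra commuting with a Virasoro algebra. The elliptic genus and mirror symmetry belong to the second description. Physics passes from one to the other by perturbation theory in a parameter $\alpha'$.

Sheaves of vertex algebras offer a rigorous passage. The chiral de Rham complex \cite{MSV} of a Ricci-flat K\"ahler manifold contains an $N=2$ algebra (see \cite{BHS} and the survey \cite{Hel}). \'Alvarez-C\'onsul, De Arriba de La Hera and Garcia-Fernandez \cite{AAG2} extended this to solutions of the Hull--Strominger system, using the chiral de Rham complex of a string algebroid, provided that the connection on the tangent bundle is Hermitian--Yang--Mills. They had two further aims, which they left open. One is to obtain an elliptic genus by BRST reduction. The other is to show that the T-dual threefolds of \cite{GF} are $(0,2)$ mirrors in Borisov's vertex algebra approach \cite{Bor}, as they had done for homogeneous Hopf surfaces \cite{AAG1}, and to recover the index of Isra\"el and Sarkis \cite{IS}.

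In this paper we remove the Hermitian--Yang--Mills hypothesis and reach both aims, by changing the sheaf. In the chiral de Rham complex each boson has a fermionic partner. The anomalies therefore cancel, and the term $\tr R\wedge R$ has to be supplied by an extra gauge field, which must then be an instanton. We use instead the fields of the heterotic sigma model: a $\beta\gamma$ system, one fermion for each real tangent direction, and the gauge fermions. Now $\tr R\wedge R$ is a quantum effect. We determine exactly when the $N=2$ relations hold, and find the Hull--Strominger system with a single correction.

Several ideas come from earlier work. Holomorphic chiral differential operators and their anomaly are due to Gorbounov, Malikov and Schechtman \cite{GMS}. Witten \cite{Wit} identified them with the perturbative half-twisted $(0,2)$ model, and Cheung \cite{Ch} constructed Dolbeault resolutions for them. Our sheaf, with one of its supercurrents, is a resolution of this kind. What is new is a second, conjugate, supercurrent built from the metrics, and the calculation of the bracket between the two. That operator products of chiral fields can encode gravitational equations was seen in the bosonic case by Losev, Marshakov and Zeitlin \cite{LMZ} and, exactly in $\alpha'$, by Hohm, Siegel and Zwiebach \cite{HSZ}. Our winding sectors use a fibrewise lattice vertex algebra, in the spirit of \cite{DS}. For the chiral de Rham complex of a circle bundle, see \cite{LM}.

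\subsection*{Outline and main results}

Let $X$ be a complex manifold of dimension $n$ with a holomorphic volume form $\Omega$, and let $V$ be a holomorphic vector bundle of rank $r$. Let $\omega=ig_{j\bar p}\,dz^j\wedge d\bar z^p$ and $h$ be Hermitian metrics on $X$ and $V$, with Chern curvatures $R$ and $F$. Write $H_{kl\bar p}=\p_kg_{l\bar p}-\p_lg_{k\bar p}$ and $H_{\bar q\bar sj}=\p_{\bar q}g_{j\bar s}-\p_{\bar s}g_{j\bar q}$ for the torsion, and define a real $(1,1)$-form by
\begin{equation}\label{eq:kappa}
\kappa_\omega=\Lambda_\omega(\ddb\omega)-\tfrac i2\,g^{k\bar q}g^{l\bar s}H_{kl\bar p}H_{\bar q\bar sj}\,dz^j\wedge d\bar z^p .
\end{equation}
Fix a real constant $\ep=\alpha'/2\neq0$. By the \emph{quantum Hull--Strominger system} we mean
\begin{equation}\label{eq:QHS}
\begin{split}
d(\|\Omega\|_\omega\,\omega^{n-1})&=0,\\
F\wedge\omega^{n-1}&=0,\\
\ddb(\omega+\ep\kappa_\omega)&=\tfrac\ep2\left(\tr R\wedge R-\tr F\wedge F\right).
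\end{split}
\end{equation}
Without $\kappa_\omega$, this is Strominger's original system. When the torsion is of order $\alpha'$, the new term is of order $\alpha'^2$, and it is consistent with supergravity at that order (Remark \ref{rem:MP}).

Let $\tau$ be any $(1,1)$-form satisfying the Bianchi identity
\begin{equation}\label{eq:Bianchi}
\ddb\tau=\tfrac12\left(\tr R\wedge R-\tr F\wedge F\right).
\end{equation}
In Section \ref{sec:sheaf} we attach canonically to $(\omega/\ep,h,\tau)$ a sheaf of vertex algebras $\cA$, the \emph{heterotic chiral complex}. It has odd global sections $G^\pm$ and an even global section $J$, given by \eqref{eq:G} and \eqref{eq:J}. Our main result is the following.

\begin{theorem}\label{th:main}
The sections $J$, $G^\pm$ and $L^+=G^+_{(0)}G^--\frac12TJ$ satisfy the relations of the $N=2$ superconformal algebra if and only if $(\omega,h)$ solves \eqref{eq:QHS} and $\tau=\omega/\ep+\kappa_\omega$. In that case the central charge is $3n$, and these sections commute with a global Virasoro element $L^-$ of central charge $2n+r$ such that $L^++L^-$ is a conformal vector of $\cA$.
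\end{theorem}

Here $T$ is the translation operator. For a solution of \eqref{eq:QHS}, the form $\tau=\omega/\ep+\kappa_\omega$ satisfies \eqref{eq:Bianchi}. Hence every solution has a vertex algebra with $(0,2)$ superconformal symmetry, with the central charges of the sigma model. Its BRST operator is $Q=G^+_{(0)}$. Let $N$ count the fermions in $V$ minus those in $V^*$, and set
\[
\mathbb E_{q,y}=\bigotimes_{k\geq1}S_{q^k}(T^{1,0}\oplus T^*_{1,0})\otimes\Lambda_{-yq^{k-1/2}}V\otimes\Lambda_{-y^{-1}q^{k-1/2}}V^*.
\]

\begin{theorem}\label{th:BRST}
For a solution of \eqref{eq:QHS}, the BRST cohomology $H(\cA(X),Q)$ is the cohomology of a sheaf $\cD$ of holomorphic chiral differential operators. If $X$ is compact, it is a conformal vertex superalgebra with finite-dimensional weight spaces, and
\[
\Str\, q^{L_0^-}y^N=\int_X\ch(\mathbb E_{q,y})\Td(X).
\]
\end{theorem}

Our third result concerns the threefolds of \cite{GP,FY}. Let $S$ be a $K3$ surface with a Ricci-flat K\"ahler form $\omega_S$ and a bundle $(V,h)$ such that $F\wedge\omega_S=0$. Let $\Gamma$ be the even unimodular lattice of signature $(2,2)$, with an orthogonal splitting $\Gamma\otimes\R=\Gamma_+\oplus\Gamma_-$ into a positive and a negative definite plane. Let $\gamma\in\Gamma\otimes H^2(S,\Z)$ satisfy
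\begin{equation}\label{eq:tadpole}
\gamma\in\Gamma_+\otimes H^{1,1}_{\mathrm{prim}}(S,\R),\qquad\int_S\ch_2(V)+\tfrac12(\gamma,\gamma)=-24 .
\end{equation}
Each primitive isotropic sublattice $I\subset\Gamma$ of rank two determines a principal $\mathbb T^2$-bundle $X_I\to S$, with Chern classes $(m,\gamma)$ for $m\in I$. Changing $I$ is T-duality.

\begin{theorem}\label{th:mirror}
For every $\ep>0$ there is a sheaf of vertex algebras $\cB=\bigoplus_{\alpha\in\Gamma}\cB_\alpha$ on $S$, with an $N=2$ structure of central charge $9$, such that for every $I$:
\begin{enumerate}
\item[\textup{(1)}] $X_I$ is a complex threefold with a holomorphic volume form, non-K\"ahler if $\gamma\neq0$, and carries a solution of \eqref{eq:QHS} for the pull-back of $V$;
\item[\textup{(2)}] $\bigoplus_{\alpha\in I}\cB_\alpha$, with its $N=2$ structure, is isomorphic to the sheaf of $\mathbb T^2$-finite sections of the heterotic chiral complex of this solution.
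\end{enumerate}
\end{theorem}

The summands with $\alpha\notin I$ are the winding sectors of $X_I$. In Section \ref{sec:mirror} we deduce the mirror pairs and the index of Isra\"el and Sarkis.

We also solve \eqref{eq:QHS} on K\"ahler Calabi--Yau manifolds (Proposition \ref{prop:CY}). This covers every stable bundle with the required Chern classes when $\alpha'$ is small and negative, and small deformations of the tangent bundle for generic $\alpha'$ of either sign. For a general stable bundle and $\alpha'>0$ we obtain only a formal power series solution.

Section \ref{sec:geometry} contains geometric preliminaries. Theorems \ref{th:main} and \ref{th:BRST} are proved in Section \ref{sec:N2}, and Theorem \ref{th:mirror} in Section \ref{sec:examples}. The longer calculations are deferred to two appendices.

\section{The quantum Hull--Strominger system}\label{sec:geometry}

\subsection{Adapted coordinates and gauge data}

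In this section we fix notation and write the equations in the form in which they will arise. A holomorphic chart is \emph{adapted} if $\Omega=dz^1\wedge\dots\wedge dz^n$. Such charts cover $X$. Greek indices run over both types, $x^\mu$ stands for $z^j$ and $\bar z^p$, and repeated indices are summed. The function
\[
f=\tfrac12\log|\det(g_{j\bar p})|=-\log\|\Omega\|_\omega
\]
is globally defined. If $A$ is the Chern connection form in a holomorphic frame, the first two equations in \eqref{eq:QHS} read
\begin{equation}\label{eq:local}
\p_j(e^fg^{j\bar p})=0,\qquad g^{j\bar p}\p_{\bar p}A_j=0 .
\end{equation}
The components of $\tau$ and $\kappa_\omega$ are normalized like those of $\omega$. Thus
\begin{equation}\label{eq:kappaloc}
\begin{split}
\kappa_{j\bar p}={}&g^{k\bar q}\left(\p_k\p_{\bar q}g_{j\bar p}+\p_j\p_{\bar p}g_{k\bar q}-\p_k\p_{\bar p}g_{j\bar q}-\p_j\p_{\bar q}g_{k\bar p}\right)\\
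&-\tfrac12g^{k\bar q}g^{l\bar s}H_{kl\bar p}H_{\bar q\bar sj}.
\end{split}
\end{equation}

For Theorem \ref{th:mirror} we need slightly more general gauge data. Let $\Gamma$ be any non-degenerate even lattice, of rank $d$. Choose a holomorphic Hermitian line bundle for each element of a basis, and take tensor products to obtain $\cL^\alpha$ for all $\alpha\in\Gamma$. In a holomorphic frame $e^\alpha$ with $e^\alpha\otimes e^{\beta}=e^{\alpha+\beta}$, the Chern connections are $\nabla e^\alpha=(A^\Gamma,\alpha)e^\alpha$, for a $(1,0)$-form $A^\Gamma$ with values in $\Gamma_\C$. From now on $A$ and $F=\dbar A$ include this component, and $\tr F\wedge F$ includes the term $(F^\Gamma\wedge F^\Gamma)$. Theorems \ref{th:main} and \ref{th:BRST} are the case $\Gamma=0$.

\subsection{Linearization at a K\"ahler metric}

Let $\omega_0$ be K\"ahler with $\|\Omega\|_{\omega_0}=1$. Write $\Lambda=\Lambda_{\omega_0}$, and let $\square\geq0$ be the Dolbeault Laplacian.

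\begin{lemma}\label{lem:lin}
The derivatives at $\omega_0$ of $\|\Omega\|_\omega\omega^{n-1}/(n-1)!$ and of $\kappa_\omega$ in the direction $\delta$ are
\[
*\left(\tfrac12(\Lambda\delta)\omega_0-\delta\right)\qquad\text{and}\qquad\Lambda\ddb\delta .
\]
Furthermore, $\ddb\Lambda\ddb\delta=-\square\,\ddb\delta$.
\end{lemma}

\begin{proof}
The derivative of $\|\Omega\|_\omega$ is $-\frac12\Lambda\delta$, and $\delta\wedge\omega_0^{n-2}/(n-2)!=*((\Lambda\delta)\omega_0-\delta)$. The second formula holds because $\omega_0$ has no torsion. Finally, the K\"ahler identities give $\dbar\Lambda\chi=i\p^*\chi$ for a closed $(2,2)$-form $\chi$, and hence $\ddb\Lambda\chi=-\square\chi$.
\end{proof}

\begin{remark}\label{rem:MP}
Let $\omega=\omega_0+O(\ep)$ be a power series solution of \eqref{eq:QHS}. Put $\chi=\ddb\omega=O(\ep)$ and $\hat\omega=\omega+\ep\kappa_\omega=\omega+\ep\Lambda\chi+O(\ep^3)$. By the K\"ahler identities, $\frac12(\Lambda^2\chi)\omega_0-\Lambda\chi$ is coclosed. So, modulo $\ep^3$, the metric $\hat\omega$ is conformally balanced and satisfies the uncorrected Bianchi identity for its Chern connection. McOrist and Picard \cite{MP} derive these same equations from supergravity through order $\alpha'^2$, also after redefining the metric by a term quadratic in curvature. We make no claim about string theory at higher orders.
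\end{remark}

\section{The heterotic chiral complex}\label{sec:sheaf}

In Sections \ref{sec:sheaf} and \ref{sec:N2} and in the appendices we absorb $\ep$ into the metric, so that $g$ and $\omega$ stand for $g/\ep$ and $\omega/\ep$. This leaves $R$, $\kappa_\omega$ and $df$ unchanged, and positivity of $g$ will not be used.

\subsection{Background on free fields}

We use $\lambda$-brackets as in \cite{Kac} and write $ab=a_{(-1)}b$, with longer products bracketed from the right. Two sections \emph{commute} if their $\lambda$-bracket vanishes. Our sheaves are graded by a \emph{weight} in $\frac12\Z$ and a \emph{degree} in $\Gamma$, and sections are finite sums of homogeneous ones.

Let $\cJ$ be the sheaf of commutative vertex algebras of jets, given locally by $C^\infty(U)[T^kx^\mu:k\geq1]$ with $T\varphi=\p_\mu\varphi\,Tx^\mu$. We regard a one-form $\zeta$ as the section $\zeta_\mu Tx^\mu$. Consider the bundle
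\[
E=(TX\otimes\C)\oplus V\oplus V^*
\]
with the symmetric pairing given by $g$ and by duality. A \emph{frame} will mean a local frame of $E$ with constant pairings, together with a multiplicative frame $e^\alpha$ of the $\cL^\alpha$. Given a frame, form
\[
\cC|_U=\cJ\otimes\mathsf F\otimes V_\Gamma ,
\]
where $\mathsf F$ is the algebra of free fermions of weight $\frac12$ on the frame of $E$, and $V_\Gamma$ is the lattice vertex algebra, generated by the $e^\alpha$.

A change of frame extends to a unique $\cJ$-linear isomorphism. For fermions this is clear from the brackets. For $e^\alpha\mapsto\exp(\phi,\alpha)\,e^\alpha$, with $\phi\colon U\to\Gamma_\C$, it is the exponential of the zero mode of $\phi\in\cJ\otimes\Gamma_\C$, and it sends a Heisenberg current $a\in\Gamma_\C$ to $a+(a,T\phi)$. So $\cC$ is a global sheaf. It contains the smooth sections of $E$ and of the $\cL^\alpha$, which we call \emph{matter fields}. Those of $V$, $V^*$ and $\cL^\alpha$ are called \emph{charged fields}. We write $b(v)$ for the fermion given by a vector field $v$, and
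\[
b_\mu=b(\p_\mu),\qquad c^j=g^{j\bar p}b_{\bar p},\qquad c^{\bar p}=g^{j\bar p}b_j .
\]

Take a local basis of closed complex one-forms, with dual vector fields $\p_\mu$. The smooth $\beta\gamma$ system \cite{MSV,LL} is obtained by freely adjoining to $\cJ$ even fields $\beta_\mu$ of weight one with
\begin{equation}\label{eq:free}
\lb{\beta_\mu}{\varphi}=\p_\mu\varphi,\qquad\lb{\beta_\mu}{\beta_\nu}=0 .
\end{equation}
Its tensor product with $\mathsf F\otimes V_\Gamma$ is a \emph{free field algebra} containing $\cC$.

\begin{definition}
A \emph{chiral extension} is a graded sheaf of vertex algebras containing $\cC$ which is locally isomorphic, identically on $\cC$, to a free field algebra. A \emph{current} is a section of weight one and degree zero.
\end{definition}

We will use three standard properties of chiral extensions (cf.\ \cite{GMS}).
\begin{enumerate}
\item[(F1)] A current whose zero mode kills all functions and matter fields is a one-form. Indeed, a current is a sum of a term linear in the $\beta_\mu$, a fermion bilinear, a Heisenberg current and a one-form. The first three are detected on functions, on $E$ and on the $\cL^\alpha$, respectively.
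\item[(F2)] A section of degree zero and positive weight which commutes with all sections is zero.
\item[(F3)] Currents $\beta'_\mu$ which satisfy \eqref{eq:free} and commute with a frame identify the extension with the corresponding free field algebra. The homomorphism exists by freeness. Modulo $\cC$, the $\beta'_\mu$ differ from given free fields $\beta_\mu$ by an invertible matrix, so it is bijective on the graded sheaf associated to the filtration by the number of $\beta$'s.
\end{enumerate}

\subsection{Momentum systems and the Bianchi identity}

The aim of this section is to single out a local chiral extension with no automorphisms. The Bianchi identity will be the only obstruction.

\begin{definition}\label{def:momentum}
A \emph{momentum system} in a chiral extension over an adapted chart is a family of currents $P_j,P_{\bar p}$ such that:
\begin{enumerate}
\item[(M1)] the zero mode of $P_\mu$ acts as $\p_\mu$ on functions and as $\nabla_\mu$ on charged fields, $P_j$ commutes with all $b_k,c^k$, and $P_{\bar p}$ commutes with all $b_{\bar q},c^{\bar q}$;
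\item[(M2)] $\lb{P_j}{P_k}=\lb{P_{\bar p}}{P_{\bar q}}=0$.
\end{enumerate}
Its \emph{flux} is the $(1,1)$-form $\tau$ with components
\[
\tau_{j\bar p}=P_{\bar p\,(1)}P_j+M_{j\bar p},\qquad M_{j\bar p}=\tr\left(g^{-1}\p_jg\;g^{-1}\p_{\bar p}g\right).
\]
\end{definition}

The definition is symmetric under the exchange of barred and unbarred indices. Hence each formula derived from it has a \emph{conjugate} formula.

We calculate in the \emph{standard frame}, formed by $b_{\bar p}$, $c^{\bar p}$, a holomorphic frame of $V$, its dual, and holomorphic $e^\alpha$. The Lie algebra $\mathfrak g=\mathfrak{gl}_n\oplus\mathfrak{gl}_r\oplus\Gamma_\C$ acts on their span, with the $b_{\bar p}$ spanning the standard representation of $\mathfrak{gl}_n$. Let $\la\,,\ra$ be the sum of the two trace forms and the lattice form. For a smooth map $a\colon U\to\mathfrak g$, the usual fermion bilinears and Heisenberg currents give a current $\cur(a)$ in $\cC$. Its zero mode acts as $a$ on matter fields, and
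\begin{equation}\label{eq:jj}
\lb{\cur(a)}{\cur(a')}=\cur([a,a'])+\lambda\la a,a'\ra+\la Ta,a'\ra .
\end{equation}
Consider the $\mathfrak g$-valued $(1,0)$-form $\theta=(g^{-1}\p g,A)$, whose first component sends $b_{\bar p}$ to $g^{k\bar q}\p g_{k\bar p}\,b_{\bar q}$. The operator $\p_j+\theta_j$ kills $b_k$ and $c^k$, and equals $\nabla_j$ on charged fields. Moreover $\p\theta+\frac12[\theta\wedge\theta]=0$. So the Chern--Simons form of $\theta$ is
\[
CS(\theta)=\la\theta\wedge\dbar\theta\ra-\tfrac16\la\theta\wedge[\theta\wedge\theta]\ra,\qquad dCS(\theta)=\la\dbar\theta\wedge\dbar\theta\ra .
\]

\begin{proposition}\label{prop:local}
Let $U$ be a polydisc in an adapted chart. A chiral extension over $U$ with a momentum system of flux $\tau$ exists if and only if $\tau$ satisfies \eqref{eq:Bianchi}. Any two are related by a unique isomorphism which is the identity on $\cC$ and preserves the $P_\mu$.
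\end{proposition}

\begin{proof}
Set $B_{j\bar p}=\tau_{j\bar p}-M_{j\bar p}$, $B_{jk}=-\frac12\la\theta_j,\theta_k\ra$ and
\[
\Xi=-\p\left(B_{j\bar p}\,dz^j\wedge d\bar z^p\right)-\tfrac12CS(\theta).
\]
This form has type $(3,0)+(2,1)$, and Lemma \ref{lem:transgression} gives
\begin{equation}\label{eq:dXi}
d\Xi=-\ddb\tau+\tfrac12\left(\tr R\wedge R-\tr F\wedge F\right).
\end{equation}
Given any currents $P_\mu$ in a chiral extension, define $\hat\beta_\mu$ by
\begin{equation}\label{eq:P}
P_{\bar p}=\hat\beta_{\bar p},\qquad P_j=\hat\beta_j+\cur(\theta_j)+B_{j\mu}Tx^\mu .
\end{equation}
Condition (M1) says that $\hat\beta_\mu$ acts as $\p_\mu$ on functions and commutes with the standard frame. Assume this. We claim that the $P_\mu$ satisfy (M2) and have flux $\tau$ if and only if
\begin{equation}\label{eq:hatbeta}
\lb{\hat\beta_\mu}{\hat\beta_\nu}=\Xi_{\mu\nu\rho}Tx^\rho .
\end{equation}

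When we expand $\lb{P_j}{P_k}$ by \eqref{eq:jj}, the terms in $\cur$ cancel because $\p\theta+\frac12[\theta\wedge\theta]=0$. The additional terms in $\lambda$ add up to $\la\theta_j,\theta_k\ra+B_{jk}+B_{kj}=0$. What remains is
\begin{align*}
\lb{P_j}{P_k}-\lb{\hat\beta_j}{\hat\beta_k}&=\left(\p_jB_{k\rho}-\p_kB_{j\rho}+\p_\rho B_{jk}+\la\p_\rho\theta_j,\theta_k\ra\right)Tx^\rho\\
&=-\Xi_{jk\rho}Tx^\rho .
\end{align*}
Also $P_{\bar p\,(1)}P_j=\hat\beta_{\bar p\,(1)}\hat\beta_j+B_{j\bar p}$. Thus (M2) and the flux condition say that all $\hat\beta_{\mu(1)}\hat\beta_\nu$ vanish and that \eqref{eq:hatbeta} holds when $\mu,\nu$ have the same type. In that case (F1) gives $\lb{\hat\beta_\mu}{\hat\beta_\nu}=Z_{\mu\nu\rho}Tx^\rho$ for all $\mu,\nu$. The tensor $Z$ is skew in $\mu,\nu$. It is also skew in $\nu,\rho$, as one sees by applying the derivation $\hat\beta_{\mu(0)}$ to $\hat\beta_{\nu(1)}\hat\beta_\rho=0$. Among any three indices two have the same type, so $Z=\Xi$. This proves the claim.

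The Jacobi identity for \eqref{eq:hatbeta} is $d\Xi=0$, so \eqref{eq:Bianchi} is necessary by \eqref{eq:dXi}. Conversely, if $d\Xi=0$, the Dolbeault lemma and the holomorphic Poincar\'e lemma give a $(2,0)$-form $C$ with $dC=\Xi$. Under the substitution
\begin{equation}\label{eq:C}
\hat\beta_\mu=\beta_\mu+C_{\mu\nu}Tx^\nu,
\end{equation}
equation \eqref{eq:hatbeta} becomes $\lb{\beta_\mu}{\beta_\nu}=0$. Hence \eqref{eq:P} and \eqref{eq:C} define a momentum system in the free field algebra. By (F3), every other one is isomorphic to it. The isomorphism is unique because $\cC$ and the $P_\mu$ generate.
\end{proof}

\subsection{The global sheaf}

To compare charts, we encode a momentum system in its two \emph{supercurrents}
\begin{equation}\label{eq:G}
G^+=c^{\bar p}P_{\bar p}-T(\p_{\bar p}f\,c^{\bar p}),\qquad G^-=c^jP_j-T(\p_jf\,c^j).
\end{equation}
We write $Q=G^+_{(0)}$, $Q_1=G^+_{(1)}$, $\bar Q=G^-_{(0)}$ and $\bar Q_1=G^-_{(1)}$. For a function $\varphi$ and a charged field $s$, the Wick formula gives
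\begin{equation}\label{eq:Q}
Q\varphi=\p_{\bar p}\varphi\,c^{\bar p},\qquad Qc^{\bar p}=0,\qquad Qb_{\bar p}=P_{\bar p},\qquad Qs=c^{\bar p}\nabla_{\bar p}s,
\end{equation}
and the conjugate formulae. In particular, $G^\pm$ determine the $P_\mu$.

\begin{proposition}\label{prop:global}
If $\tau$ satisfies \eqref{eq:Bianchi}, there is a chiral extension $\cA$ over $X$ with global sections $G^\pm$ which, in every adapted chart, are the supercurrents of a momentum system of flux $\tau$. It is unique up to a unique isomorphism which is the identity on $\cC$ and preserves $G^\pm$.
\end{proposition}

\begin{proof}
Take a momentum system in an adapted chart $z$, and let $z'$ be a second adapted chart. Put $P'_j=\bar Qb'_j$ and $P'_{\bar p}=Qb'_{\bar p}$. For a holomorphic vector field $w$ we have
\begin{equation}\label{eq:Yw}
\bar Qb(w)=w^lP_l+(\p_kw^l\,c^k)b_l .
\end{equation}
So $P'_j$ acts on functions and charged fields as required. The holomorphic functions and the fields $b_j,c^j,P_j$ form a $bc$-$\beta\gamma$ system, and $b'_j,c'^j,P'_j$ are their images under the coordinate change of \cite{MSV}. By \cite[Theorems 3.7 and 4.2]{MSV}, the primed fields satisfy the same relations, and $c'^jP'_j=c^jP_j$ when the Jacobian determinant is $1$. The conjugate statements hold too. Hence the $P'_\mu$ form a momentum system with the same supercurrents. Its flux is $\tau$ by Lemma \ref{lem:flux}.

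The local models of Proposition \ref{prop:local} are therefore uniquely isomorphic on overlaps. Uniqueness implies the cocycle condition.
\end{proof}

We call $\cA$ the \emph{heterotic chiral complex}. It is generated by $\cC$ and $G^\pm$.

\section{The $N=2$ superconformal structure}\label{sec:N2}

\subsection{Generators of supersymmetry}

We first collect the relations which hold without any equation on the metrics. Define
\begin{equation}\label{eq:J}
J=c^{\bar p}b_{\bar p}+Tf .
\end{equation}

\begin{lemma}\label{lem:J}
The section $J$ is global and equals $-(c^jb_j+Tf)$. Furthermore,
\[
\lb JJ=n\lambda,\qquad\lb J{G^\pm}=\pm G^\pm,\qquad\lb{G^\pm}{G^\pm}=0 .
\]
\end{lemma}

\begin{proof}
For functions $\varphi,\varphi'$ and fermions $a,a'$ in a frame,
\[
(\varphi a)(\varphi'a')=\varphi\varphi'(aa')+\varphi'(T\varphi)\,a_{(0)}a'.
\]
Hence $c^{\bar p}b_{\bar p}$ is unchanged by a transformation of determinant $1$, and $c^jb_j=-c^{\bar p}b_{\bar p}-2Tf$. This gives the first two assertions. The bracket $\lb JJ$ is that of $n$ free $bc$ systems. Since $G^+=c^{\bar p}P_{\bar p}-TQf$, we have
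\[
\lb J{G^+}=c^{\bar p}P_{\bar p}-(\lambda+T)Qf+\lambda Qf=G^+ .
\]
Each of $c^{\bar p}P_{\bar p}$ and $Qf$ commutes with itself, and their mutual bracket is $Q^2f=0$. So $\lb{G^+}{G^+}=0$. The relations for $G^-$ are the conjugate ones.
\end{proof}

It remains to understand the current
\[
K=G^+_{(1)}G^- .
\]
The next result, proved in Appendix \ref{app:K}, is where the equations appear.

\begin{proposition}\label{prop:K}
For every function $\varphi$,
\begin{equation}\label{eq:K1}
K_{(0)}\varphi=e^{-f}\p_{\bar p}(e^fg^{j\bar p})\,\p_j\varphi-e^{-f}\p_j(e^fg^{j\bar p})\,\p_{\bar p}\varphi .
\end{equation}
If the first equation in \eqref{eq:local} holds, then for every charged field $s$
\begin{equation}\label{eq:K2}
K_{(0)}s=g^{j\bar p}(\p_{\bar p}A_j)s,\qquad K_{(0)}b_j=(\tau_{j\bar p}-\kappa_{j\bar p})c^{\bar p}.
\end{equation}
\end{proposition}

\subsection{Proof of the main theorem}

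We prove Theorem \ref{th:main} for general $\Gamma$. The only change in the statement is that $L^-$ has central charge $2n+r+d$.

\begin{proof}[Proof of Theorem \ref{th:main}]
The zero mode of $J$ kills functions and charged fields, and $J_{(0)}b_j=b_j=g_{j\bar p}c^{\bar p}$. The $N=2$ relations include $K=J$. By Proposition \ref{prop:K}, they imply \eqref{eq:local} and $\tau=\omega+\kappa_\omega$. Together with \eqref{eq:Bianchi}, this is \eqref{eq:QHS}.

Conversely, assume these equations. Then $(K-J)_{(0)}$ kills functions, charged fields and the $b_j$. On fermions it is skew for the pairing and commutes with $J_{(0)}$, so it kills the $b_{\bar p}$ as well. By (F1), $K=J+\zeta$ for a one-form $\zeta$. By Lemma \ref{lem:J},
\[
G^+_{(2)}G^-=[J_{(1)},G^+_{(1)}]G^-=J_{(1)}K=n .
\]
The higher products vanish for reasons of weight, so skew-symmetry gives $G^-_{(1)}G^+=-K$. Since $Q_1^2=\bar Q_1^2=0$, both $Q_1$ and $\bar Q_1$ kill $K$. They also kill $J$, and hence $\zeta$. But $Q_1\zeta=\zeta_{\bar p}c^{\bar p}$ and $\bar Q_1\zeta=\zeta_jc^j$ by \eqref{eq:Q1}. Therefore $\zeta=0$ and
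\[
\lb{G^+}{G^-}=Y+\lambda J+\tfrac n2\lambda^2,\qquad Y=L^++\tfrac12TJ .
\]
The remaining relations follow formally (cf.\ \cite{Get}). The Jacobi identity for $G^+,G^+,G^-$ gives $\lb{G^+}Y=\lambda G^+$, and hence $\lb{L^+}{G^+}=(T+\frac32\lambda)G^+$. The exchange $(J,G^\pm)\mapsto(-J,G^\mp)$ fixes $L^+$, so the same holds for $G^-$. As $J$ and $L^+$ are expressed by products of $G^\pm$, the Jacobi identity now shows that $J$ is primary of weight one and that $L^+$ is a Virasoro element of central charge $3n$.

It remains to construct $L^-$. In the free field algebra given by \eqref{eq:P} and \eqref{eq:C}, let $L^{\mathrm{fr}}$ be the sum of $\beta_\mu Tx^\mu$ and the standard conformal vectors of $\mathsf F$ and $V_\Gamma$. Its central charge is $4n+(n+r)+d$. Functions, matter fields and the $P_\mu$ are primary for it. So is $c^jP_j$, as a sum of products of commuting primaries. Therefore
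\[
\lb{L^{\mathrm{fr}}}{G^-}=(T+\tfrac32\lambda)G^--\tfrac12\lambda^2\bar Qf,\qquad\lb{T^2f}{G^-}=-\lambda^2\bar Qf,
\]
and likewise for $G^+$. Thus $L=L^{\mathrm{fr}}-\frac12T^2f$ is a conformal vector, with the same central charge and weights, for which functions, matter fields and $G^\pm$ are all primary. The difference of two such local vectors commutes with generators of $\cA$, so $L$ is global by (F2). Finally, $L^-=L-L^+$ commutes with $G^\pm$, hence with $J$ and $L^+$. It is therefore a Virasoro element of central charge $2n+r+d$.
\end{proof}

\subsection{The half-twist}

The BRST cohomology can be read off from the local model, by the homotopy argument of \cite{MSV,Ch}. Call the eigenvalue of $J_{(0)}$ the \emph{charge}, and the weight minus half the charge the \emph{twisted weight}. The operator $Q$ raises the charge by one. It preserves the twisted weight, the degree and $N$. We prove Theorem \ref{th:BRST} in each degree $\alpha\in\Gamma$, with the formula
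\begin{equation}\label{eq:genus}
\Str_{H(\cA_\alpha(X),Q)}\,q^{L_0^-}y^N=\frac{q^{(\alpha,\alpha)/2}}{\prod_{k\geq1}(1-q^k)^d}\int_Xe^{c_1(\cL^\alpha)}\ch(\mathbb E_{q,y})\Td(X).
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:BRST}]
In the local model $P_{\bar p}=\beta_{\bar p}$, because $C$ has type $(2,0)$. Identify $c^{\bar p}$ with $d\bar z^p$. Then $\cA(U)$ is obtained by applying monomials in the modes
\[
\beta_{\mu(-k)},\quad x^\mu_{(-k-1)},\quad b_{\bar p(-k)},\quad c^{\bar p}_{(-k-1)}\qquad(k\geq1)
\]
to $\Omega^{0,*}(U)\otimes\mathsf F_V\otimes V_\Gamma$, where $\mathsf F_V$ is generated by the frames of $V$ and $V^*$. The operator $Q$ commutes with the unbarred modes and with $\mathsf F_V\otimes V_\Gamma$, and equals $\dbar$ on $\Omega^{0,*}(U)$. Its anticommutator with $(b_{\bar p}T\bar z^p)_{(1)}$ multiplies a monomial by the sum of the integers $k$ over its barred modes. So the monomials containing a barred mode span an acyclic summand, and the others span a sum of Dolbeault complexes.

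Hence $(\cA,Q)$ has a single cohomology sheaf $\cD$, in charge zero. Locally $\cD$ is the holomorphic $\beta\gamma$ system tensored with $\mathsf F_V\otimes V_\Gamma$. Its gluing maps are the natural ones on holomorphic functions and charged fields, so it is a sheaf of chiral differential operators.

Fix the degree and the twisted weight. The complex is then bounded. The usual filtration of free fields \cite{MSV,GMS} on its terms is finite, and the quotients are sheaves of smooth sections of vector bundles. The terms are thus acyclic, and $H(\cA(X),Q)=H^*(X,\cD)$. The operators $L^+_{-1}=[Q,\bar Q]$ and $L_0^+-\frac12J_{(0)}=[Q,\bar Q_1]$ vanish in cohomology. So $L^-$ induces a conformal vector whose grading is the twisted weight.

The same filtration on $\cD_\alpha$ has holomorphic vector bundles as quotients. The modes of $\beta_j$ and $z^j$ contribute the symmetric powers in $\mathbb E_{q,y}$, and those of $\mathsf F_V$ the exterior powers. The lattice contributes $\cL^\alpha$ tensored with a Fock space on $d$ bosons. Finite-dimensionality and \eqref{eq:genus} follow from the Riemann--Roch theorem for compact complex manifolds.
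\end{proof}

\begin{remark}
Suppose that $\Gamma=0$ and $c_1(V)=0$. We have $c_1(X)=0$, and $\ch_2(V)=\ch_2(X)$ by \eqref{eq:Bianchi}. Replacing $y$ by $y^{-1}q^{1/2}$ and multiplying by $q^{(r-n)/12}y^{-r/2}$ therefore turns \eqref{eq:genus} into the $(0,2)$ elliptic genus, which transforms as a Jacobi form of weight $0$ and index $r/2$, with a character \cite{Gri}.
\end{remark}

\section{Examples and mirror symmetry}\label{sec:examples}

We now restore the parameter $\ep$.

\subsection{K\"ahler Calabi--Yau manifolds}

Our first examples are obtained by perturbation, as in \cite{LY,CPY} for the classical system. The difference is that $\kappa_\omega$ raises the order of the equation.

\begin{proposition}\label{prop:CY}
Let $(X,\Omega)$ be compact of dimension $n\geq3$, with a Ricci-flat K\"ahler form $\omega_0$, and let $\Gamma=0$.
\begin{enumerate}
\item[\textup{(1)}] If $V$ is $\omega_0$-stable, with $c_1(V)=0$ and $\ch_2(V)=\ch_2(X)$ in real cohomology, then \eqref{eq:QHS} has a smooth solution for all small $\ep<0$.
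\item[\textup{(2)}] If $T^{1,0}$ is stable and $V_t$ is a deformation of it, then, for $\ep$ outside a discrete subset of $\R\setminus\{0\}$, \eqref{eq:QHS} has a smooth solution on $V_t$ for all small $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Normalize $\|\Omega\|_{\omega_0}=1$. Let $\cW^k$ be the space of real coclosed $(1,1)$-forms of Sobolev class $k$ orthogonal to the harmonic forms, with $k$ large. By Hodge theory, the orthogonal projection $\Pi$ onto it has kernel $\ker\p\dbar$ and commutes with $\square$. Also, $\ddb$ maps $\cW^k$ isomorphically onto the exact real $(2,2)$-forms of class $k-2$.

For small $\eta\in\cW^k$, define a conformally balanced metric $\omega(\eta)$ by
\[
\|\Omega\|_\omega\,\omega^{n-1}=\omega_0^{n-1}+(n-1)!*\eta .
\]
By Lemma \ref{lem:lin}, $\omega(\eta)=\omega_0-\eta+(\Lambda\eta)\omega_0/(n-2)+O(\eta^2)$. The Uhlenbeck--Yau theorem \cite{UY} solves the second equation in \eqref{eq:QHS} at $\eta=0$. Since $V$ is simple and $c_1(V)=0$, the implicit function theorem gives a solution $h(\eta)$ of class $k$, depending smoothly on $\eta$. Define $W(\eta)\in\cW^k$ by $\ddb W=\frac12(\tr R\wedge R-\tr F\wedge F)$. The last equation becomes $\Pi(\omega+\ep\kappa_\omega)=\ep W$. By Lemma \ref{lem:lin}, this is
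\begin{equation}\label{eq:fixed}
(1-\ep\square)\,\mathsf A\eta=\ep W(\eta)-q_0(\eta)-\ep q_1(\eta),
\end{equation}
where $\mathsf A\eta=-\eta+\Pi((\Lambda\eta)\omega_0)/(n-2)$, and the smooth maps $q_0\colon\cW^k\to\cW^k$ and $q_1\colon\cW^k\to\cW^{k-2}$ vanish to second order at $0$.

For a function $\varphi=\square\phi$, the K\"ahler identities give $\Pi(\varphi\omega_0)=\varphi\omega_0+\ddb\phi$, which has trace $(n-1)\varphi$. So $\eta\mapsto\Pi((\Lambda\eta)\omega_0)/(n-1)$ is idempotent, and $\mathsf A$ is invertible, with eigenvalues $-1$ and $1/(n-2)$. For $-1\leq\ep<0$, the operators $(1-\ep\square)^{-1}$ on $\cW^k$ and $\ep(1-\ep\square)^{-1}\colon\cW^{k-2}\to\cW^k$ are uniformly bounded. For small $\ep<0$, the contraction principle therefore solves \eqref{eq:fixed} in a ball of radius $O(|\ep|)$.

In case (2), $h$ and $W$ also depend smoothly on $t$, and $\eta=0$ is a solution at $t=0$ for every $\ep$. The linearization $(1-\ep\square)\mathsf A-\ep\,dW_0\colon\cW^k\to\cW^{k-2}$ complexifies to a holomorphic family of Fredholm operators on $\C\setminus\{0\}$, invertible for small $\ep<0$. It is thus invertible outside a discrete set, and there the implicit function theorem applies.

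Finally, consider the last equation in \eqref{eq:QHS} together with $\square dd^*\eta=0$. This is a quasilinear system of order four in $\eta$, whose principal symbol depends only on the value of $\eta$. At $\eta=0$, an element of the kernel of the symbol is a form $\eta'$ on a complex hyperplane with $\eta'=(\Lambda\eta')\omega_0/(n-2)$ on that hyperplane. Taking the trace gives $\eta'=0$. So the system is overdetermined elliptic for small $\eta$. Elliptic regularity, applied alternately to $h$ and $\eta$, shows that both are smooth.
\end{proof}

\begin{remark}
In case (1), equation \eqref{eq:fixed} has a unique solution in formal power series in $\ep$ without constant term. For $\ep>0$ the operator $1-\ep\square$ has small eigenvalues, and we do not know whether a smooth solution always exists.
\end{remark}

\subsection{$K3$ surfaces}

In dimension two the small eigenvalues can be controlled. Take the data of Theorem \ref{th:mirror}. Let $\cL^\alpha$ be the line bundle with $c_1(\cL^\alpha)=(\alpha,\gamma)$ and harmonic curvature. By \eqref{eq:tadpole}, $F^\Gamma$ is primitive with values in $\Gamma_+\otimes\C$, and $\tr R_S\wedge R_S-\tr F\wedge F$ has integral zero. So there is a real function $\rho$ such that
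\[
\tfrac12\left(\tr R_S\wedge R_S-\tr F\wedge F\right)=\ddb(\rho\,\omega_S).
\]

\begin{proposition}\label{prop:K3}
For these gauge data and every $\ep>0$, the system \eqref{eq:QHS} on $S$ has solutions $\omega=e^u\omega_S$ of arbitrarily large volume.
\end{proposition}

\begin{proof}
The first two equations hold for all $u$. With $\Delta=\Lambda_{\omega_S}\ddb$, one has
\[
\kappa_\omega=(\Delta u)\,\omega_S+i\p u\wedge\dbar u,\qquad\tr R\wedge R=\tr R_S\wedge R_S+2(\p\dbar u)^2 .
\]
Since $\ddb(i\p u\wedge\dbar u)=(\p\dbar u)^2$, the Monge--Amp\`ere terms cancel. For $v=u-\log\ep$, the last equation becomes
\begin{equation}\label{eq:Liouville}
\Delta v+e^v=\rho+t,
\end{equation}
where $t$ is a constant at our disposal. We choose it to avoid resonances, by the method of \cite{MM}.

For large $t$, put $v_0=\log(t+\rho)$ and $v_{k+1}=\log(t+\rho-\Delta v_k)$. By induction, $v_k-\log t$ is a smooth function of $(1/t,x)$ up to $1/t=0$, where it vanishes, and $v_{k+1}-v_k=O(t^{-k-2})$ with all derivatives. So $\tilde v=v_{10}$ solves \eqref{eq:Liouville} with error $\mathcal E=\Delta(v_{10}-v_9)=O(t^{-11})$, and $\p_te^{\tilde v}\geq\frac12$.

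Let $t\in[t_0,2t_0]$. By the min-max principle, the eigenvalues of $\mathsf D=\Delta+e^{\tilde v}$ increase with $t$ at speed at least $\frac12$. By Weyl's law, only $O(t_0^2)$ of them ever exceed $-1$. Hence, for $t$ outside a set of measure $O(1)$, none lies in $[-t_0^{-2},t_0^{-2}]$. For such $t$, the $L^2$ norm of $\mathsf D^{-1}$ is at most $t_0^2$. Two applications of the elliptic estimate bound its norm on the Sobolev algebra $W^{4,2}$ by $O(t_0^4)$. So, for large $t_0$, the map
\[
\phi\longmapsto-\mathsf D^{-1}\left(\mathcal E+e^{\tilde v}(e^\phi-1-\phi)\right)
\]
is a contraction of the ball of radius $t_0^{-6}$. Its fixed point is smooth, and $v=\tilde v+\phi$ solves \eqref{eq:Liouville}, with $e^v=t+O(1)$.
\end{proof}

\subsection{Torus fibrations over $K3$ surfaces}

We now use Theorem \ref{th:main} in both directions. The solution on $S$ gives an $N=2$ structure, and this structure forces the equations on each threefold $X_I$. The splitting of the $N=2$ algebra into a base part and a free part is familiar in physics \cite{MeM}.

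Let $\cA_S$, $J_S$ and $G_S^\pm$ be given by a solution in Proposition \ref{prop:K3}. Choose $\nu\in\Gamma_-\otimes\C$ with $(\nu,\nu)=0$ and $(\nu,\bar\nu)=-1$, and put $\nu'=-\bar\nu$. The $\Gamma_-$-component of $A^\Gamma$ is closed, so we may use holomorphic frames in which it vanishes. Changes between such frames fix the Heisenberg currents $\nu$ and $\nu'$, which are therefore global. By \eqref{eq:jj} and \eqref{eq:P}, they commute with the $P_\mu$, and so with $J_S$ and $G^\pm_S$.

Let $\cB$ be the tensor product of $\cA_S$ with one complex free fermion $\psi,\bar\psi$, where $\lb\psi{\bar\psi}=1$. Set
\begin{equation}\label{eq:GB}
G^+=G_S^++\psi\nu',\qquad G^-=G_S^-+\bar\psi\nu,\qquad J=J_S+\psi\bar\psi .
\end{equation}
This is a sum of two commuting $N=2$ structures, of central charges $6$ and $3$. It does not depend on $I$.

\begin{proof}[Proof of Theorem \ref{th:mirror}]
\emph{The geometry.} The bundle $\pi\colon X_I\to S$ is the unitary torus bundle whose functions of weight $m\in I$ are the sections of $\cL^m$. Horizontal lifts act on them by $\nabla$. Each $a\in\Gamma_\C$ defines a vertical vector field $\xi_a$, acting on $\cL^m$ by $(a,m)$, and $\overline{\xi_\nu}=\xi_{\nu'}$. Since $\Gamma_-\cap(I\otimes\R)=0$, these two fields span the complexified vertical space. Let $\sigma$ be the one-form vanishing on horizontal vectors with $\sigma(\xi_\nu)=1$ and $\sigma(\xi_{\nu'})=0$.

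The form $d\sigma$ is a combination of components of $F^\Gamma$, so locally $d\sigma=\dbar\p\phi$ for a complex function $\phi$ on $S$. Hence
\[
\sigma=dw+a_jdz^j,\qquad a_j=\p_j\phi,
\]
for a local function $w$. The charts $(z^1,z^2,w)$ define a complex structure, and they are adapted to $\Omega_S\wedge\sigma$. If $\gamma\neq0$, some class $(m,\gamma)\neq0$ is killed by $\pi^*$. A holomorphic surjection from a compact K\"ahler manifold is injective on real cohomology, so $X_I$ is then not K\"ahler. We give it the metric
\[
\omega_I=e^u\omega_S+i\ep\,\sigma\wedge\bar\sigma .
\]
Its function $f$ is that of the base, up to a constant. We identify the fermions of horizontal vectors with those of $S$, and set $b(\xi_\nu)=\psi$ and $b(\xi_{\nu'})=\bar\psi$.

\emph{The free fields.} Put $\cB^I=\bigoplus_{m\in I}\cB_m$. The sign cocycle of $V_\Gamma$ is symmetric on $I$, so we may trivialize it there. Let $m_1,m_2$ be a basis of $I$, and $n_1,n_2$ the dual basis of a complementary isotropic plane in $\Gamma_\C$. The part of $V_\Gamma$ with degrees in $I$ is the $\beta\gamma$ system whose functions are the Laurent polynomials in $e^{m_1},e^{m_2}$ and whose $\beta$'s are $n_1,n_2$. The Heisenberg current $m$ is $T\log e^m$.

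Now $dz^j$, $d\bar z^j$, $d\log e^{m_1}$ and $d\log e^{m_2}$ are a basis of closed one-forms on $\pi^{-1}(U)$. Let $\cA'$ be its free field algebra, for the metric $\omega_I/\ep$, the bundle $\pi^*V$ and the zero lattice. Then $\cB^I(U)$ is exactly the algebra of $\mathbb T^2$-finite sections of $\cA'$.

\emph{The momentum system.} In the chart $(z^1,z^2,w)$, the unbarred coordinate fermions of $X_I$ are
\[
\tilde b_j=b_j+a_j\psi,\qquad\tilde b_w=\psi,\qquad\tilde c^j=c^j,\qquad\tilde c^w=\bar\psi-a_kc^k .
\]
Define currents in $\cA'$ by
\[
\tilde P_j=P_j+a_j\nu+(\p_ka_j)c^k\psi,\qquad\tilde P_w=\nu,
\]
and by the conjugate formulae, in which $\psi,\nu$ are exchanged with $\bar\psi,\nu'$. They act on functions by the coordinate vector fields, and on charged fields by the pulled-back connection. Since $\p_ka_j=\p_ja_k$ and $(\nu,\nu)=0$, the currents $\tilde P_j,\tilde P_w$ commute with the fermions displayed above and with one another. So we have a momentum system. The same symmetry gives
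\[
\tilde c^j\tilde P_j+\tilde c^w\tilde P_w=c^jP_j+\bar\psi\nu .
\]
Hence its supercurrents are those in \eqref{eq:GB}. Likewise, its current \eqref{eq:J} is $J_S+\psi\bar\psi$.

By Proposition \ref{prop:local}, its flux satisfies \eqref{eq:Bianchi}. Since \eqref{eq:GB} is an $N=2$ structure, Theorem \ref{th:main} shows that $\omega_I$ solves \eqref{eq:QHS} and that the flux is $\omega_I/\ep+\kappa_{\omega_I}$. This proves (1). By Proposition \ref{prop:global}, $\cA'$ is canonically, hence equivariantly, the heterotic chiral complex over $\pi^{-1}(U)$. The resulting maps on $\cB^I(U)$ agree on overlaps, because they agree on functions, fermions and $G^\pm$, which generate. This proves (2).
\end{proof}

\subsection{Mirror pairs and the supersymmetric index}\label{sec:mirror}

The zero mode of $T\log e^m$ acts on $\cB_\alpha$ by $(m,\alpha)$. So the class of $\alpha$ in $\Gamma/I=H_1(\mathbb T^2,\Z)$ is a winding number, and $\cB$ is the heterotic chiral complex of $X_I$ completed by its winding sectors.

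By the symmetry of Definition \ref{def:momentum}, reversing the complex structure of a solution, while keeping the unitary connection on $V$, leaves the sheaf unchanged. It replaces $(J,G^\pm)$ by $(-J,G^\mp)$, which is the \emph{mirror involution}. Theorem \ref{th:mirror} therefore gives the following.

\begin{corollary}
Suppose that $\Gamma=I\oplus\hat I$, with both summands isotropic. Let $X=X_I$, and let $\hat X$ be the complex conjugate of $X_{\hat I}$. The completed heterotic chiral complexes of $X$ and $\hat X$ are isomorphic. The isomorphism takes the Fourier modes of each to winding modes of the other, and induces the mirror involution on the $N=2$ algebra.
\end{corollary}

\begin{example}
By surjectivity of the period map, there is a $K3$ surface whose Picard lattice has an orthogonal basis $\gamma_1,\gamma_2$ with $\gamma_a^2=-4$. It has no $(-2)$-classes, so its K\"ahler cone is the positive cone, and we can take $\omega_S$ orthogonal to $\gamma_1$ and $\gamma_2$. Let $m_1,m_2$ and $n_1,n_2$ be dual bases of $I$ and $\hat I$, and let $k_1,k_2$ be positive integers. Let $\Gamma_+$ be spanned by the vectors $n_a+k_am_a$, and set
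\[
\gamma=(n_1+k_1m_1)\otimes\gamma_1+(n_2+k_2m_2)\otimes\gamma_2 .
\]
For trivial $V$, condition \eqref{eq:tadpole} is $k_1+k_2=6$. The Chern classes of $X$ and $\hat X$ are $(\gamma_1,\gamma_2)$ and $(k_1\gamma_1,k_2\gamma_2)$ (cf.\ \cite{GF}). By the homotopy sequence, $X$ is simply connected, while $\pi_1(\hat X)=\Z/k_1\times\Z/k_2$. So these are non-K\"ahler mirror threefolds which are not homotopy equivalent.
\end{example}

To finish, we calculate the half-twist of $\cB$. Let $Q_S$ be the BRST operator of the base. We have $\cA_{S,\alpha}(S)=\cA^0_\alpha\otimes\mathsf M_\alpha$, where $\mathsf M_\alpha$ is the Fock module of $\nu,\nu'$ and $\cA_\alpha^0$ is the subspace killed by their positive modes. Put $\mathsf H_\alpha=H(\cA_\alpha^0,Q_S)$, graded by the twisted weight $\mathsf w$. Write $\alpha=\alpha_++\alpha_-$ with $\alpha_\pm\in\Gamma_\pm$.

\begin{proposition}
The BRST cohomology of $\cB(S)$ is $\bigoplus_{\alpha\in\Gamma\cap\Gamma_+}\mathsf H_\alpha\otimes(\C\oplus\C\psi)$. Furthermore,
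\begin{multline}\label{eq:IS}
\sum_{\alpha\in\Gamma}|q|^{-(\alpha_-,\alpha_-)}\Str_{\mathsf H_\alpha}q^{\mathsf w}y^N\\
=\sum_{\alpha\in\Gamma}\frac{q^{(\alpha_+,\alpha_+)/2}\,\bar q^{-(\alpha_-,\alpha_-)/2}}{\prod_{k\geq1}(1-q^k)^2}\int_Se^{(\alpha,\gamma)}\ch(\mathbb E_{q,y})\Td(S),
\end{multline}
and the terms with $\alpha_-=0$ add up to the supertrace of $-J_{(0)}q^{\mathsf w}y^N$ on this cohomology.
\end{proposition}

\begin{proof}
The complex $\cB_\alpha(S)$ is the tensor product of $(\cA_\alpha^0,Q_S)$ with the complex formed by $\mathsf M_\alpha$ and the fermions $\psi,\bar\psi$. On the second factor, $[Q,\bar\psi_{(0)}]=(\nu',\alpha)$, so this factor is acyclic unless $\alpha_-=0$. If $\alpha_-=0$, it is the Koszul complex pairing the derivatives of $\bar\psi$ with those of $\nu'$, and the derivatives of $\nu$ with those of $T\psi$. Its cohomology is $\C\oplus\C\psi$, where $\psi$ is odd of charge one. This gives the first and last assertions. Formula \eqref{eq:IS} follows from \eqref{eq:genus} with $d=4$, after dividing by the character of the two bosons $\nu,\nu'$.
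\end{proof}

Up to normalization and spectral flow, the right-hand side of \eqref{eq:IS} is the dressed elliptic genus, from which Isra\"el and Sarkis \cite{IS} obtain their supersymmetric index.

\appendix

\section{Basic identities}

Here we prove the two identities used in Section \ref{sec:sheaf}. The first explains why the tangent bundle and the gauge bundle enter \eqref{eq:Bianchi} with opposite signs.

\begin{lemma}\label{lem:transgression}
Let $\vartheta=g^{-1}\p g$. Then
\[
\p\dbar\left(M_{j\bar p}\,dz^j\wedge d\bar z^p\right)=-\tfrac12\left(\tr\dbar\vartheta\wedge\dbar\vartheta+\tr R\wedge R\right).
\]
\end{lemma}

\begin{proof}
Put $\chi=g^{-1}\dbar g$ and $\Sigma=\vartheta\chi+\chi\vartheta$, omitting wedges. The form on the left is $\p\dbar\tr(\vartheta\chi)$. Since $\chi$ is the Chern connection form of $T^{0,1}$, we have $\tr(\p\chi)^2=\tr R^2$. The Maurer--Cartan equation gives $\p\vartheta=-\vartheta^2$, $\dbar\chi=-\chi^2$ and $\dbar\vartheta=-\p\chi-\Sigma$. Hence
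\[
\dbar\tr(\vartheta\chi)=-\tr((\p\chi)\chi)-\tr(\vartheta\chi^2).
\]
Using $\tr\Sigma^2=-2\tr(\vartheta^2\chi^2)$, we also have
\[
\p\tr(\vartheta\chi^2)=\tfrac12\tr\Sigma^2+\tr((\p\chi)\Sigma)=\tfrac12\left(\tr(\dbar\vartheta)^2-\tr(\p\chi)^2\right).
\]
Apply $\p$ to the first formula and substitute the second.
\end{proof}

Let $D_kw^l=\p_kw^l+w^jg^{l\bar s}\p_jg_{k\bar s}$. This differs from the Chern covariant derivative by a torsion term, so it is a tensor.

\begin{lemma}\label{lem:flux}
For a momentum system of flux $\tau$ and holomorphic vector fields $w,v$,
\[
(Qb(\bar v))_{(1)}\bar Qb(w)=\tau_{j\bar p}w^j\bar v^p-g^{k\bar s}g_{l\bar q}\,D_kw^l\,\overline{D_sv^q}.
\]
Consequently, the flux determined by $G^\pm$ is the same in every adapted chart.
\end{lemma}

\begin{proof}
For currents $Y,Z$, a function $\varphi$ and fermions $a,a'$, the Borcherds identity gives $Y_{(1)}Z=Z_{(1)}Y$ and
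\[
(\varphi Y)_{(1)}Z=\varphi\,(Y_{(1)}Z)-Y_{(0)}Z_{(0)}\varphi,\qquad Z_{(1)}(aa')=(Z_{(0)}a)_{(0)}a'.
\]
Take $Z=Qb(\bar v)$. By the conjugate of \eqref{eq:Yw}, its zero mode acts as $\bar v$ on functions and sends $b_{\bar s}$ to $-\overline{\p_sv^q}\,b_{\bar q}$. So it kills holomorphic functions and sends $c^k=g^{k\bar s}b_{\bar s}$ to $-g^{k\bar s}\overline{D_sv^q}\,b_{\bar q}$. Then \eqref{eq:Yw} gives
\[
Z_{(1)}\bar Qb(w)=w^j\,Z_{(1)}P_j-g^{k\bar s}g_{l\bar q}\,\p_kw^l\,\overline{D_sv^q}.
\]
The conjugate of this identity, applied to $\bar v$ and $\p_j$, is
\[
P_{j(1)}Z=\bar v^p(\tau_{j\bar p}-M_{j\bar p})-g^{k\bar s}g_{l\bar q}\,D_k(\p_j)^l\,\overline{\p_sv^q}.
\]
Since $M_{j\bar p}=g^{k\bar s}g_{l\bar q}D_k(\p_j)^l\,\overline{D_s(\p_p)^q}$, the two identities combine to give the formula. For the last assertion, apply it to the coordinate fields of another chart.
\end{proof}

\section{Proof of Proposition \ref{prop:K}}\label{app:K}

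We first calculate $Q_1$. Since $c^{\bar p}$ commutes with $P_{\bar q}$,
\[
Q_1=\sum_{a\in\Z}c^{\bar p}_{(a)}P_{\bar p\,(-a)}+(Qf)_{(0)} .
\]
Let $Y$ be a product of fermions $b_{\bar p}$, or of fermions $c^{\bar p}$, possibly followed by one charged field of the standard frame. On $\varphi Y$, only the term $a=0$ of the sum contributes. On a one-form $\zeta$, only $a=-1$ does. Hence
\begin{equation}\label{eq:Q1}
Q_1(\varphi Y)=e^{-f}\p_{\bar p}(e^f\varphi)\;c^{\bar p}_{(0)}Y,\qquad Q_1\zeta=\zeta_{\bar p}c^{\bar p}.
\end{equation}
In particular $Q_1$ kills functions, charged fields and the $b_j$, while $\bar Q_1b_j=\p_jf$.

On $P_j$, the term $a=-1$ gives $(\tau_{j\bar p}-M_{j\bar p})c^{\bar p}$. By (M1) we have $P_{j(0)}c^{\bar q}=-g^{k\bar q}\p_jg_{k\bar p}\,c^{\bar p}$, so the term $a=0$ gives $\p_{\bar q}(g^{k\bar q}\p_jg_{k\bar p})c^{\bar p}$. The other terms of the sum vanish, and $(Qf)_{(0)}P_j=-P_{j(0)}Qf$. Therefore
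\begin{equation}\label{eq:Q1P}
Q_1P_j=\left(\tau_{j\bar p}-M_{j\bar p}-\p_j\p_{\bar p}f+e^{-f}\p_{\bar q}\left(e^fg^{k\bar q}\p_jg_{k\bar p}\right)\right)c^{\bar p}.
\end{equation}

The commutator formula gives
\[
K_{(0)}=Q_1\bar Q+\bar QQ_1-Q\bar Q_1-\bar Q_1Q .
\]
On a function this is $Q_1(g^{j\bar p}\p_j\varphi\,b_{\bar p})-\bar Q_1(g^{j\bar p}\p_{\bar p}\varphi\,b_j)$. By \eqref{eq:Q1} and its conjugate, the second derivatives of $\varphi$ cancel, and we obtain \eqref{eq:K1}.

Assume now that $\p_j(e^fg^{j\bar p})=0$. Then $K_{(0)}$ is linear over functions, so we may take the charged field $s$ in the standard frame. In this case $Qs=0$, and
\[
K_{(0)}s=Q_1(g^{j\bar p}b_{\bar p}\,A_js)=g^{j\bar p}(\p_{\bar p}A_j)s .
\]

Finally,
\begin{equation}\label{eq:Kb}
K_{(0)}b_j=Q_1P_j-\p_j\p_{\bar p}f\,c^{\bar p}-\bar Q_1Qb_j .
\end{equation}
Since $b_j=g_{j\bar s}c^{\bar s}$, we have $Qb_j=\p_{\bar q}g_{j\bar s}\,c^{\bar q}c^{\bar s}=g^{k\bar q}g^{l\bar s}\p_{\bar q}g_{j\bar s}\,b_kb_l$. No ordering terms occur, because these fermions commute. The conjugate of \eqref{eq:Q1} gives
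\begin{align*}
\bar Q_1Qb_j&=g^{k\bar q}\,\p_k\!\left(g^{l\bar s}H_{\bar q\bar sj}\right)b_l\\
&=\left(g^{k\bar q}\p_kH_{\bar q\bar pj}-\tfrac12g^{k\bar q}g^{l\bar s}H_{kl\bar p}H_{\bar q\bar sj}\right)c^{\bar p}.
\end{align*}
We substitute this and \eqref{eq:Q1P} into \eqref{eq:Kb}, and use
\[
M_{j\bar p}+2\p_j\p_{\bar p}f=g^{k\bar q}\p_j\p_{\bar p}g_{k\bar q}.
\]
The coefficient of $c^{\bar p}$ in $K_{(0)}b_j$ is then
\begin{multline*}
\tau_{j\bar p}-g^{k\bar q}\left(\p_j\p_{\bar p}g_{k\bar q}-\p_j\p_{\bar q}g_{k\bar p}+\p_k\p_{\bar q}g_{j\bar p}-\p_k\p_{\bar p}g_{j\bar q}\right)\\
+\tfrac12g^{k\bar q}g^{l\bar s}H_{kl\bar p}H_{\bar q\bar sj}.
\end{multline*}
By \eqref{eq:kappaloc}, this equals $\tau_{j\bar p}-\kappa_{j\bar p}$. \qed

\end{document}
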